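\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\numberwithin{equation}{section}

\title[Adjoint systems and large fundamental groups]{Adjoint linear systems on varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

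\begin{document}

\begin{abstract}
Let $W$ be a smooth complex projective variety of dimension $n$ with generically large algebraic fundamental group, and let $L$ be a big line bundle on $W$. Koll\'ar proved that $K_W+L$ has a nonzero section. We obtain the optimal quantitative form of his theorem,
$$h^0(W,K_W+L)\ge \vol(L)/n!,$$
and extend it to fibrations over $W$.

For $W$ of general type we deduce that $\vol(W)\le n!\,P_2(W)$ and that $P_4(W)\ge (3/2)^n$. Moreover, every fibration $X\to W$ with general fibre $F$ satisfies $P_m(X)\ge P_m(F)P_{m-1}(W)$ for $m\ge 3$.

If in addition $\pi_1(W)$ has a generically large quotient that is torsion free and virtually abelian, we show that $|mK_W|$ is birational for all $m\ge 6$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine how many sections an adjoint line bundle must have on a variety whose fundamental group is large. The answer is that the leading term of the Riemann--Roch formula is a lower bound. There is no error term, and there is no need to pass to a multiple.

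Let $W$ be a smooth complex projective variety of dimension $n$. Assume that its algebraic fundamental group is \emph{generically large}: every positive dimensional subvariety through a very general point contributes an infinite subgroup (Definition \ref{def:large}). Varieties of maximal Albanese dimension and smooth compact locally symmetric varieties of noncompact type are examples. Koll\'ar (\cite{Ko1}, \cite[Chapters 15, 16]{Ko2}) showed that
\begin{equation}\label{eq:kollar}
h^0(W,K_W+L)\ge 1
\end{equation}
for every big line bundle $L$. For $W$ of general type he deduced that $P_2(W)\ge1$, that $P_4(W)\ge 2$, and that $|mK_W|$ is birational once $m$ exceeds a bound depending on $n$. Takayama \cite{Ta1} extended the non-vanishing to the topological fundamental group. These results leave two problems open.
\begin{itemize}
\item[(I)] What is the best lower bound in \eqref{eq:kollar} in terms of the volume of $L$? In particular, must the plurigenera grow with the volume and with the dimension of $W$?
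\item[(II)] Can the bound for birationality be made independent of $n$?
\end{itemize}
We solve the first problem. We do not solve the second in general, but we answer it for torsion free virtually abelian groups.
\smallskip

Our answer to (I) is the inequality
\begin{equation}\label{eq:main}
h^0(W,K_W+L)\ge \frac{\vol(L)}{n!},
\end{equation}
which is an equality on abelian varieties. We prove it in a relative form (Theorem \ref{thm:main}). For $W$ of general type and $m\ge2$, it gives the left hand side of
\begin{equation}\label{eq:sandwich}
(m-1)^n\,\frac{\vol(W)}{n!}\le P_m(W)\le m^n\,\frac{\vol(W)}{n!}.
\end{equation}
Hence
\begin{equation}\label{eq:conseq}
\vol(W)\le n!\,P_2(W),\qquad P_m(W)\ge\Big(\frac{m-1}{2}\Big)^n .
\end{equation}
The first of these is an inequality of Miyaoka--Yau type with no assumption on the singularities of the minimal model. No such inequality holds with $\chi(\omega_W)$ in place of $P_2(W)$, since $\chi(\omega_W)$ can vanish \cite[Example 1.13]{EL}. The relative form also gives a numerical refinement of Iitaka's inequality over $W$. If $X\to W$ is a fibration with general fibre $F$, then
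\begin{equation}\label{eq:product}
P_m(X)\ge P_m(F)\,P_{m-1}(W)\qquad\text{for } m\ge 3.
\end{equation}

Inequalities in the direction opposite to \eqref{eq:main} are well known for varieties of maximal Albanese dimension. Pardini \cite{Pa} proved the Severi inequality for surfaces by passing to the limit over \'etale covers. Barja \cite{Ba} introduced the continuous rank and proved that it is at most $L^n/n!$ when $L$ is nef, and Barja, Pardini and Stoppino \cite{BPS} replaced $L^n$ by the volume for arbitrary $L$. The right hand side of \eqref{eq:sandwich}, which is the easy one, is the counterpart of their bound in our setting.

Like Koll\'ar, we work on an \'etale cover on which the Seshadri constant $\eps$ of $L$ is large. Separating jets there gives about $\eps^n/n!$ sections. This is enough for \eqref{eq:kollar}, but the number may be negligible compared with the degree of the cover. The additional step (Theorem \ref{thm:lattice}) is that every interior lattice point of an Okounkov body of $L$ gives a section of $K_W+L$, as it does on a toric variety. The sections are lifted along a flag by means of adjoint ideals, a technique familiar from \cite{HM} and \cite{Ta2}. The Seshadri constant is then used only to ensure that the body is thick, so that its lattice points account for its volume. The link between Seshadri constants and the shape of Okounkov bodies is due to K\"uronya and Lozovanu \cite{KL}; see also \cite{WN}.
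\smallskip

For varieties of maximal Albanese dimension, problem (II) is settled by the work of Chen and Hacon \cite{CH}, Pareschi and Popa \cite{PP}, and Jiang, Lahoz and Tirabassi \cite{JLT}. Their arguments twist by elements of $\Pic^0(W)$, and this group may be trivial in our situation. We use instead a divisibility theorem: if a finite group $G$ acts freely on an abelian variety, then the continuous rank of any equivariant map of sheaves is a multiple of $|G|$ (Theorem \ref{thm:div}). As a consequence, $|mK_W|$ is birational for $m\ge 6$ whenever $W$ is of general type and $\pi_1(W)$ has a generically large, torsion free, virtually abelian quotient (Theorem \ref{thm:birational}). Embedding theorems for the free quotients of abelian varieties themselves appear in work of Chintapalli and Iyer \cite{CI}; we do not use them.

Examples and open questions are collected in \S\ref{sec:examples}.

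\section{Set-up and preliminaries}

\subsection{Notation and conventions}
The ground field is $\mathbb C$, and a variety is always irreducible and projective. A \emph{fibration} is a surjective morphism with connected fibres between smooth varieties. For a smooth variety $W$ we set $P_m(W)=h^0(W,mK_W)$ and $\vol(W)=\vol(K_W)$. We write $\J(B)$ for the multiplier ideal of an effective $\Q$-divisor $B$, and $\J(\|L\|)$ for the asymptotic multiplier ideal of a big divisor $L$. Our reference for these notions is \cite{La}. The Seshadri constant of an ample $\Q$-divisor $H$ at a point $x$ is denoted by $\eps(H,x)$.

\begin{defn}\label{def:large}
Let $W$ be a smooth variety. A homomorphism $\rho\colon\pi_1(W)\to\Gamma$ is \emph{generically large} if there is a countable union $\Omega$ of proper subvarieties of $W$ with the following property. For every positive dimensional subvariety $V\not\subseteq\Omega$, with normalization $V^\nu$, the image of $\pi_1(V^\nu)$ in $\Gamma$ is infinite.

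We say that $W$ has \emph{generically large algebraic fundamental group} if the map from $\pi_1(W)$ to its profinite completion is generically large. This property is a birational invariant of smooth varieties.
\end{defn}

\subsection{Vanishing and adjoint ideals}
The following form of Koll\'ar's theorem is \cite[Corollary 10.15]{Ko2}, applied on a log resolution of $B$ and combined with local vanishing \cite[Theorem 9.4.1]{La}.

\begin{thm}\label{thm:vanishing}
Let $f\colon X\to Z$ be a fibration. Let $N$ be a divisor on $X$ with $N\sim_\Q B+f^*H$, where $B$ is an effective $\Q$-divisor and $H$ is an ample $\Q$-divisor. Then each sheaf $R^jf_*(\OO_X(K_X+N)\otimes\J(B))$ is torsion free and has no higher cohomology.
\end{thm}

Let $S$ be a smooth prime divisor on a smooth variety $X$, and let $B$ be an effective $\Q$-divisor with $S\not\subseteq\Supp B$. Choose a log resolution $\mu\colon X'\to X$ of $S+B$ and call $S'$ the strict transform of $S$. The \emph{adjoint ideal} is
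$$\adj_S(B)=\mu_*\OO_{X'}\big(K_{X'/X}-\lfloor\mu^*B\rfloor-\mu^*S+S'\big).$$
Restricting to $S'$ and using local vanishing, as in the proof of \cite[Theorem 9.5.1]{La}, one gets an exact sequence
\begin{equation}\label{eq:adj}
0\to\J(B)\otimes\OO_X(-S)\to\adj_S(B)\to\J(S,B_{|S})\to0 .
\end{equation}
Comparing coefficients on $X'$ gives
\begin{equation}\label{eq:adj-incl}
\adj_S(B)\subseteq\J\big(B+(1-t)S\big)\qquad\text{for rational } 0<t\le1 .
\end{equation}

\subsection{\'Etale covers}
If $W$ is of general type and $\wt W\to W$ is \'etale of degree $d$, then by a theorem of Koll\'ar \cite[Theorem 11.2.23]{La}
\begin{equation}\label{eq:mult}
P_m(\wt W)=d\,P_m(W)\qquad\text{for } m\ge2 .
\end{equation}

The next statement combines an argument from \cite{Ko1} with a theorem of Ein, K\"uchle and Lazarsfeld. A closely related result appears in \cite{DD}.

\begin{prop}\label{prop:seshadri}
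Let $W$ be a smooth variety of dimension $n\ge1$ with generically large algebraic fundamental group, and let $H$ be an ample $\Q$-divisor. For every $t>0$ there is a connected finite \'etale cover $p\colon\wt W\to W$ such that $\eps(p^*H,x)\ge t$ at a very general point $x\in\wt W$.
\end{prop}

\begin{proof}
After rescaling, we may take $H$ very ample and $t\ge1$. Put $C=(nt)^n$. By \cite[Theorem 1]{EKL}, the Seshadri constant at a very general point is at least $t$ provided that, for $1\le k\le n$, every $k$-dimensional subvariety through a very general point has degree at least $(kt)^k$. So it suffices to find a cover on which all these degrees exceed $C$.

The positive dimensional subvarieties $V\subseteq W$ of degree at most $C$ form finitely many families. We stratify the bases so that normalization commutes with taking fibres and the normalized families are topological fibre bundles. The images of the groups $\pi_1(V^\nu)$ in $\pi_1(W)$ therefore fall into finitely many conjugacy classes. Let $\Omega$ be as in Definition \ref{def:large}. We can then choose a finite quotient of $\pi_1(W)$ in which $\pi_1(V^\nu)$ has image of order greater than $C$, for all such $V$ not contained in $\Omega$. Let $p$ be the corresponding Galois cover.

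Take a positive dimensional subvariety $\wt V\not\subseteq p^{-1}(\Omega)$ and set $V=p(\wt V)$. Then $\deg\wt V$ is the product of $\deg V$ and the order of the image of $\pi_1(V^\nu)$ in the Galois group. At least one of these two factors exceeds $C$.
\end{proof}

\section{Lattice points and adjoint sections}\label{sec:lattice}

No assumption on fundamental groups is made in this section. The data are:
\begin{itemize}
\item a smooth variety $W$ of dimension $n\ge1$ and a point $x\in W$;
\item the blow-up $\sigma\colon W'\to W$ at $x$, with exceptional divisor $E\cong\pp^{n-1}$;
\item a flag $W'=Z_0\supset Z_1\supset\dots\supset Z_n$, where $Z_1=E$ and $Z_i$ is a linear subspace of $E$ of dimension $n-i$.
\end{itemize}

\subsection{Okounkov bodies}
A flag $Z_\bullet$ attaches a vector $\nu(D)=(u_1,\dots,u_n)$ to every effective $\Q$-divisor $D$ on $Z_0$. Here $u_1$ is the coefficient of $Z_1$ in $D$, $u_2$ is the coefficient of $Z_2$ in $(D-u_1Z_1)_{|Z_1}$, and so on. The same recipe applies to nonzero sections of line bundles, and to flags that stop at a positive dimensional subvariety. Sections with distinct values of $\nu$ are linearly independent.

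For a big $\Q$-divisor $L$ on $W$ we set
$$S(L)=\{\nu(D)\mid 0\le D\sim_\Q\sigma^*L\}\subset\Q^n .$$
This set is closed under rational convex combinations. Its closure $\Delta(L)\subset\R_{\ge0}^n$ is the \emph{Okounkov body} of $L$, and we denote the interior by $\Delta(L)^\circ$. By \cite[Theorem A and Lemma 1.4]{LM} we have
\begin{equation}\label{eq:LM}
\vol_{\R^n}\Delta(L)=\frac{\vol(L)}{n!},\qquad h^0(W,L)\le\#\big(\Delta(L)\cap\Z^n\big),
\end{equation}
where in the second formula $L$ is integral.

\begin{lem}\label{lem:count}
Assume that $L\sim_\Q H+R$, where $H$ is ample, $R$ is effective and $x\notin\Supp R$. If $\theta:=n/\eps(H,x)$ is smaller than $1$, then
$$(1-\theta)^n\frac{\vol(L)}{n!}\le\#\big(\Delta(L)^\circ\cap\Z^n\big)\le\#\big(\Delta(L)\cap\Z^n\big)\le(1+\theta)^n\frac{\vol(L)}{n!}.$$
\end{lem}

\begin{proof}
Write $\Delta=\Delta(L)$. We first find a simplex in $\Delta$, as in \cite{KL}. Since $H$ is ample and $R$ misses $x$, we have $0\in\Delta$. For rational $0<t<\eps(H,x)$ the divisor $\sigma^*H-tE$ is ample. By Serre vanishing, for $k$ large and divisible every section of $\OO_E(kt)$ extends to a section of $k(\sigma^*H-tE)$. Apply this to the $kt$-th powers of homogeneous coordinates adapted to the flag. We find that $tv_1,\dots,tv_n\in\Delta$, where $v_1=e_1$ and $v_i=e_1+e_i$ for $i\ge2$.

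The $v_i$ form a basis of $\Z^n$, so $Q=\{\sum t_iv_i\mid 0\le t_i<1\}$ is a fundamental domain for $\Z^n$. By convexity, $Q\subseteq\theta\Delta$.

The sets $u+Q$ with $u\in\Delta\cap\Z^n$ are disjoint and lie in $(1+\theta)\Delta$. This gives the upper bound. If $z\in(1-\theta)\Delta^\circ$, then $z+Q$ lies in $\Delta^\circ$ and contains a lattice point. Hence the sets $u-Q$ with $u\in\Delta^\circ\cap\Z^n$ cover $(1-\theta)\Delta^\circ$, and the lower bound follows.
\end{proof}

\subsection{The lifting theorem}
We now show that interior lattice points produce sections.

\begin{thm}[Lifting theorem]\label{thm:lattice}
Let $f\colon X\to W$ be a fibration that is smooth over $x$, and set $F=f^{-1}(x)$. Let $N$ be a divisor on $X$ with $N\sim_\Q B+f^*L$, where $L$ is a big $\Q$-divisor and $B$ is an effective $\Q$-divisor. Assume that $F\not\subseteq\Supp B$ and that $\J(F,B_{|F})=\OO_F$. Then
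$$h^0(X,K_X+N)\ge h^0(F,K_F+N_{|F})\cdot\#\big(\Delta(L)^\circ\cap\Z^n\big).$$
\end{thm}

The proof is an induction along the flag, which we carry out in a lemma.

\begin{lem}\label{lem:lift}
Let $f\colon X\to Z$ be a fibration and set $d=\dim Z$. Let $Z=Z_0\supset\dots\supset Z_d$ be a complete flag of smooth subvarieties; if $d>0$, assume that $f$ is smooth over $Z_1$. Put $X_i=f^{-1}(Z_i)$ and $F=X_d$. Let $N$ be a divisor on $X$ with
$$N\sim_\Q B+f^*(D+H),$$
where the $\Q$-divisors $B$, $D$ and $H$ satisfy:
\begin{itemize}
\item $B\ge0$, $F\not\subseteq\Supp B$ and $\J(F,B_{|F})=\OO_F$;
\item $D\ge0$, and the entries $u_1,\dots,u_d$ of $\nu(D)$ are positive integers;
\item $H$ is ample.
\end{itemize}
Then for every sufficiently small rational $\eta>0$ there is a subspace
$$V\subseteq H^0\big(X,\OO_X(K_X+N)\otimes\J(B+(1-\eta)f^*D)\big)$$
of dimension $r:=h^0(F,K_F+N_{|F})$ such that $\nu(s)=(u_1-1,\dots,u_d-1)$, with respect to $X_\bullet$, for every nonzero $s\in V$.
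\end{lem}

\begin{proof}
If $d=0$, we take $V=H^0(F,K_F+N)$. Let $d>0$. Write $D=u_1Z_1+D'$ and set
$$N'=N-u_1X_1,\qquad B_\eta=B+(1-\eta)f^*D'.$$
Then $N'\sim_\Q B+f^*(D'+H)$ and $N'_{|F}\sim N_{|F}$. Neither $B$ nor $f^*D'$ contains $X_1$, and $\nu(D'_{|Z_1})=(u_2,\dots,u_d)$. So the inductive hypothesis applies to $X_1\to Z_1$. For small $\eta$ it gives an $r$-dimensional space $V'$ of sections of
$$\mathcal Q=\OO_{X_1}(K_{X_1}+N'_{|X_1})\otimes\J(X_1,B_{\eta|X_1}),$$
whose nonzero elements have value $(u_2-1,\dots,u_d-1)$.

Twisting \eqref{eq:adj} by $K_X+X_1+N'$, we get an exact sequence $0\to\mathcal K\to\mathcal M\to\mathcal Q\to0$ with
$$\mathcal K=\OO_X(K_X+N')\otimes\J(B_\eta),\qquad \mathcal M=\OO_X(K_X+X_1+N')\otimes\adj_{X_1}(B_\eta).$$
We have $N'\sim_\Q B_\eta+f^*(H+\eta D')$, and $H+\eta D'$ is ample for small $\eta$. Thus Theorem \ref{thm:vanishing} applies to $\mathcal K$. The sheaf $f_*\mathcal Q$ is supported on $Z_1$ and $R^1f_*\mathcal K$ is torsion free, so $f_*\mathcal M\to f_*\mathcal Q$ is surjective. Since $H^1(Z,f_*\mathcal K)=0$, the map $H^0(\mathcal M)\to H^0(\mathcal Q)$ is surjective as well.

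Choose a subspace of $H^0(\mathcal M)$ that maps isomorphically onto $V'$, and multiply it by the equation of $(u_1-1)X_1$. The result is an $r$-dimensional space $V$ of sections of $K_X+N$, whose nonzero elements have the required value.

It remains to check the vanishing condition. If $\eta u_1\le1$, then by \eqref{eq:adj-incl} the sections in $V$ lie in the ideal
$$\J\big(B_\eta+(1-\eta u_1)X_1\big)\otimes\OO_X(-(u_1-1)X_1)=\J\big(B_\eta+(1-\eta)u_1X_1\big).$$
This ideal is $\J(B+(1-\eta)f^*D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $u\in\Delta(L)^\circ\cap\Z^n$. Its entries are positive. We claim that $\sigma^*L\sim_\Q D+H$, where $H$ is ample, $D\ge0$ and $\nu(D)=u$.

Write $\sigma^*L\sim_\Q D_0+H_0$ with $H_0$ ample and $D_0\ge0$. For small rational $t>0$, the rational point
$$u'=\frac{u-t\,\nu(D_0)}{1-t}$$
lies in $\Delta(L)^\circ$. It therefore lies in a simplex with vertices in $S(L)$, and its barycentric coordinates are rational. So $u'=\nu(D_1)$ for some effective $D_1\sim_\Q\sigma^*L$. The claim follows with $D=(1-t)D_1+tD_0$ and $H=tH_0$.

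The variety $X'=X\times_WW'$ is the blow-up of $X$ along $F$. It is smooth, and $X'\to W'$ is smooth over $E$ with fibres isomorphic to $F$. Let $N'$ be the pull-back of $N$, so that $h^0(X',K_{X'}+N')=h^0(X,K_X+N)$.

For each $u$ as above, Lemma \ref{lem:lift} gives a subspace $V_u\subseteq H^0(X',K_{X'}+N')$ of dimension $h^0(F,K_F+N_{|F})$. The function $\nu$ takes the constant value $u-(1,\dots,1)$ on $V_u\setminus\{0\}$. Hence the sum of the spaces $V_u$ is direct.
\end{proof}

\section{Volume inequalities}

Here $W$ denotes a smooth variety of dimension $n\ge1$ with generically large algebraic fundamental group.

\subsection{The optimal non-vanishing theorem}
Inequality \eqref{eq:main} is the case $X=W$, $B=0$ of the following statement.

\begin{thm}[Optimal non-vanishing]\label{thm:main}
Let $f\colon X\to W$ be a fibration with general fibre $F$. Let $N$ be a divisor on $X$ with $N\sim_\Q B+f^*L$, where $B$ is an effective $\Q$-divisor and $L$ is a big $\Q$-divisor. Then
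$$h^0\big(X,\OO_X(K_X+N)\otimes\J(B)\big)\ge r\,\frac{\vol(L)}{n!},$$
where $r=h^0\big(F,\OO_F(K_F+N_{|F})\otimes\J(F,B_{|F})\big)$.
\end{thm}

\begin{proof}
Assume first that $L$ is ample, that $B$ has simple normal crossing support and that $\lfloor B\rfloor=0$. Then both multiplier ideals in the statement are trivial.

Fix $0<\theta<1$. By Proposition \ref{prop:seshadri} there is an \'etale cover $p\colon\wt W\to W$, say of degree $d$, with $\eps(p^*L,x)\ge n/\theta$ at a very general point $x$. Put $\wt X=X\times_W\wt W$ and let $\wt N$ be the pull-back of $N$. Theorem \ref{thm:lattice} and Lemma \ref{lem:count}, applied at $x$, give
$$h^0(\wt X,K_{\wt X}+\wt N)\ge r\,(1-\theta)^n\,\frac{d\,\vol(L)}{n!}.$$
Set $\mathcal G=f_*\OO_X(K_X+N)$. The direct image of $\OO_{\wt X}(K_{\wt X}+\wt N)$ on $\wt W$ is $p^*\mathcal G$. By Theorem \ref{thm:vanishing}, neither $\mathcal G$ nor $p^*\mathcal G$ has higher cohomology. Therefore
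$$h^0(\wt X,K_{\wt X}+\wt N)=\chi(p^*\mathcal G)=d\,\chi(\mathcal G)=d\,h^0(X,K_X+N).$$
We divide by $d$ and let $\theta$ tend to $0$.
\smallskip

In the general case, fix $\delta>0$. By Fujita's approximation theorem \cite[Theorem 11.4.4]{La}, there is a smooth modification $\tau\colon W_1\to W$ with $\tau^*L\sim_\Q H+R$, where $H$ is ample, $R\ge0$ and $\vol(H)>\vol(L)-\delta$. Choose a smooth modification $\mu\colon X_1\to X$ such that:
\begin{itemize}
\item $f$ lifts to a fibration $f_1\colon X_1\to W_1$;
\item the union of the support of $C:=\mu^*B+f_1^*R$ and the exceptional locus of $\mu$ is a simple normal crossing divisor.
\end{itemize}
Set $N_1=\mu^*N-\lfloor C\rfloor$. Then $N_1\sim_\Q(C-\lfloor C\rfloor)+f_1^*H$, so the first part of the proof applies to $N_1$.

By the definition of the multiplier ideal,
$$H^0(X_1,K_{X_1}+N_1)\subseteq H^0\big(X,\OO_X(K_X+N)\otimes\J(B)\big).$$
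A general fibre $F_1$ of $f_1$ misses $f_1^*R$, and $F_1\to F$ is a log resolution of $B_{|F}$. Hence $h^0(F_1,K_{F_1}+N_{1|F_1})=r$. We obtain the lower bound $r(\vol(L)-\delta)/n!$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Plurigenera}

\begin{cor}\label{cor:pluri}
If $W$ is of general type, then \eqref{eq:sandwich} and \eqref{eq:conseq} hold for every $m\ge2$.
\end{cor}

\begin{proof}
The lower bound in \eqref{eq:sandwich} is \eqref{eq:main} with $L=(m-1)K_W$.

For the upper bound, write $mK_W\sim_\Q H+R$ with $H$ ample and $R\ge0$, and fix $0<\theta<1$. Take an \'etale cover $p\colon\wt W\to W$, of degree $d$, with $\eps(p^*H,x)\ge n/\theta$ at a very general point. By \eqref{eq:mult}, \eqref{eq:LM} and Lemma \ref{lem:count},
$$d\,P_m(W)=P_m(\wt W)\le(1+\theta)^n\,d\,m^n\,\frac{\vol(W)}{n!}.$$
Again we divide by $d$ and let $\theta$ tend to $0$.

For $m=2$ we have shown that $0<\vol(W)/n!\le P_2(W)\le2^n\vol(W)/n!$. Since $P_2(W)$ is an integer, it follows that $\vol(W)/n!\ge2^{-n}$. This gives \eqref{eq:conseq}.
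\end{proof}

\begin{cor}
Let $c>0$. Consider the smooth varieties of general type, of arbitrary dimension, that have generically large algebraic fundamental group and satisfy $P_4\le c$. They form a birationally bounded family.
\end{cor}

\begin{proof}
By \eqref{eq:conseq} and \eqref{eq:sandwich}, we have $(3/2)^n\le c$ and $\vol(W)\le n!\,c$. Varieties of general type of fixed dimension and bounded volume are birationally bounded, by \cite{HM} and \cite{Ta2}.
\end{proof}

\begin{thm}[Product inequality]
Assume that $W$ is of general type, and let $f\colon X\to W$ be a fibration with general fibre $F$. Then for $m\ge2$
$$P_m(X)\ge P_m(F)\,(m-1)^n\,\frac{\vol(W)}{n!}.$$
In particular, \eqref{eq:product} holds.
\end{thm}

\begin{proof}
We may assume that $P_m(F)>0$. By \cite[Lemma 7.3]{Vi} we may also change birational models so that the following holds. There is a birational morphism from $X$ onto a smooth variety $X_0$ that contracts every divisor whose image in $W$ has codimension at least $2$.

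Fix an ample divisor $H$ on $W$ and a large integer $k$. The sheaf $\mathcal E=f_*\OO_X(mK_{X/W})$ is weakly positive \cite[Theorem III]{Vi}. So for some $b>0$ the reflexive hull of $\Sym^{kb}\mathcal E\otimes\OO_W(bH)$ is generically generated by its global sections. Over the open set where $\mathcal E$ is locally free, multiplication takes these to sections of $kbm\,K_{X/W}+bf^*H$. We thus get a linear system
$$\Lambda\subseteq|kbm\,K_{X/W}+bf^*H+P|,$$
where $P\ge0$ is exceptional over $X_0$ and does not dominate $W$. The base ideal of $\Lambda$ restricts on $F$ to $\mathfrak b^{kb}$, where $\mathfrak b$ is the base ideal of $|mK_F|$.

Take a general $D\in\Lambda$, put $c=(m-1)/(kbm)<1$, and set
$$N=(m-1)K_X+P,\qquad B=cD+(1-c)P,\qquad L=(m-1)\Big(K_W-\frac{H}{km}\Big).$$
Then $N\sim_\Q B+f^*L$, and $L$ is big because $k$ is large. By \cite[Proposition 9.2.26]{La} we have
$$\J(F,B_{|F})=\J(F,\mathfrak b^{(m-1)/m})\supseteq\mathfrak b .$$
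So the number $r$ of Theorem \ref{thm:main} equals $P_m(F)$. We conclude that
$$P_m(X)=h^0(X,mK_X+P)\ge P_m(F)\,\frac{\vol(L)}{n!}.$$
The first statement follows by letting $k\to\infty$, since the volume is continuous. The second follows from the upper bound in \eqref{eq:sandwich}, applied with $m-1$ in place of $m$.
\end{proof}

\section{Continuous ranks and pluricanonical maps}

\subsection{The divisibility theorem}
Let $A$ be an abelian variety and let $u\colon\mathcal F\to\mathcal F'$ be a morphism of coherent sheaves on $A$. Extending the terminology of \cite{Ba}, we call \emph{continuous rank} of $u$ the rank of the map
$$H^0(A,\mathcal F\otimes\alpha)\to H^0(A,\mathcal F'\otimes\alpha)$$
for general $\alpha\in\Pic^0(A)$. The next result is analogous to Atiyah's integrality conjecture for $L^2$-Betti numbers.

\begin{thm}[Divisibility theorem]\label{thm:div}
Let $G$ be a finite group acting freely on the variety $A$. Then the continuous rank of every morphism $u\colon\mathcal F\to\mathcal F'$ of $G$-linearized coherent sheaves is divisible by $|G|$.
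\end{thm}

\begin{proof}
Let $\Phi\colon D^b(A)\to D^b(\Pic^0(A))$ be the Fourier--Mukai equivalence \cite{Mu}. Let $\mathcal I$ be the image of the map of sheaves $R^0\Phi(u)$, and set $C=\Phi^{-1}(\mathcal I)$. By generic base change, the continuous rank of $u$ is the rank of $\mathcal I$. For the same reason, this rank equals $\chi(C\otimes\alpha)=\chi(C)$.

Use $\Phi$ to transport the standard t-structure of $D^b(\Pic^0(A))$ to $D^b(A)$. Each $g\in G$ is the composition of a translation and a group automorphism. By \cite[(3.1), (3.4)]{Mu}, the functor $\Phi g^*\Phi^{-1}$ is then the composition of the tensor product with a line bundle and the push-forward by an automorphism. So $g^*$ is exact for the transported t-structure.

The object $C$ is obtained from $u$ by taking cohomology in degree $0$ for this t-structure, and then the image in its heart. Both operations are defined by universal properties, so they commute canonically with the functors $g^*$. The linearizations of $\mathcal F$ and $\mathcal F'$ therefore induce isomorphisms $C\to g^*C$ that satisfy the cocycle condition.

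It follows that the ordinary cohomology sheaves $\mathcal H^j(C)$ are $G$-linearized. Since the action is free, they are pull-backs of coherent sheaves $\mathcal E_j$ under the \'etale map $A\to A/G$. Hence $\chi(C)=|G|\sum_j(-1)^j\chi(\mathcal E_j)$.
\end{proof}

\subsection{A bound independent of the dimension}

\begin{thm}\label{thm:birational}
Let $W$ be a smooth variety of general type. Assume that there is a generically large homomorphism $\rho$ from $\pi_1(W)$ onto a torsion free virtually abelian group $\Gamma$. Then:
\begin{enumerate}
\item $|mK_W|$ is birational for $m\ge6$;
\item if $\chi(\omega_W)>0$, then $|mK_W|$ is birational for $m\ge3$.
\end{enumerate}
\end{thm}

We fix the following notation for the proof:
\begin{itemize}
\item $\Gamma_0\subseteq\Gamma$ is an abelian normal subgroup of finite index, and $G=\Gamma/\Gamma_0$;
\item $p\colon Y\to W$ is the associated \'etale $G$-cover, and $Y_x=p^{-1}(x)$;
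\item $a\colon Y\to A$ is the Albanese map, which is $G$-equivariant.
\end{itemize}
Pull-backs of elements of $\Pic^0(A)$ to $Y$ are written without the symbol $a^*$.

\begin{lem}\label{lem:free}
The map $a$ is generically finite onto its image, and $G$ acts freely on $A$.
\end{lem}

\begin{proof}
Since $\Gamma_0$ is free abelian, the restriction of $\rho$ to $\pi_1(Y)$ factors through $\pi_1(A)$. So if a subvariety of $Y$ is contracted by $a$, its image $V\subseteq W$ has $\rho(\pi_1(V^\nu))$ finite. This proves the first claim.

The group $\pi_1(W)$ acts by affine maps on the universal cover of $A$. Its subgroup $\pi_1(Y)$ acts by translations, through $\pi_1(A)$. Suppose that $g\in G$ has a fixed point on $A$. Then some lift $\gamma\in\pi_1(W)$ of $g$ has a fixed point on the universal cover. The element $\gamma^{|G|}\in\pi_1(Y)$ acts as a translation with a fixed point, so it is trivial in $\pi_1(A)$. Thus $\rho(\gamma)^{|G|}=1$. As $\Gamma$ is torsion free, we get $\rho(\gamma)=1$ and hence $g=1$.
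\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:birational}]
We adapt the argument of \cite{PP}, replacing points by $G$-orbits. For $k\ge2$ set
$$\mathcal A_k=\OO_Y(kK_Y)\otimes\J(\|(k-1)K_Y\|).$$
Asymptotic multiplier ideals of big divisors depend only on the numerical class. So every section of $\OO_Y(kK_Y)\otimes\alpha$, with $\alpha\in\Pic^0(A)$, is a section of $\mathcal A_k\otimes\alpha$ \cite[Theorem 11.1.8, Example 11.3.12]{La}.

By Nadel vanishing \cite[Theorem 11.2.12]{La}, the twists of $\mathcal A_k$ by nef line bundles have no higher cohomology. Hence $R^ja_*\mathcal A_k=0$ for $j>0$, and
\begin{equation}\label{eq:IT}
H^j(A,a_*\mathcal A_k\otimes\alpha)=0\qquad\text{for all } j>0,\ \alpha\in\Pic^0(A).
\end{equation}
A sheaf $\mathcal F$ on $A$ with this vanishing property is \emph{continuously globally generated} \cite[Proposition 2.13]{PP}. This means that for every nonempty open set $T\subseteq\Pic^0(A)$, the evaluation map $\bigoplus_{\alpha\in T}H^0(\mathcal F\otimes\alpha)\otimes\alpha^{-1}\to\mathcal F$ is surjective.

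Call $k\ge1$ \emph{admissible} if $\OO_Y(kK_Y)\otimes\alpha$ has a nonzero section for general $\alpha$. By the above, every $k\ge2$ is admissible. If $\chi(\omega_W)>0$, then $\chi(\omega_Y)>0$, and $k=1$ is admissible by generic vanishing \cite{GL}. In both cases of the theorem we can thus write $m=m_1+m_2+m_3$ with each $m_i$ admissible. Put $\mathcal A=\mathcal A_{m_1+m_2}$.

There is a dense open set $U\subseteq W$ such that, for all $x\in U$:
\begin{itemize}
\item $\mathcal A$ coincides with $\OO_Y((m_1+m_2)K_Y)$ near $Y_x$;
\item $a$ is finite over a neighbourhood of $a(Y_x)$;
\item for each $i$ and for general $\alpha$, some section of $\OO_Y(m_iK_Y)\otimes\alpha$ does not vanish identically on $Y_x$.
\end{itemize}
By Lemma \ref{lem:free}, we may apply Theorem \ref{thm:div} to the direct image under $a$ of the restriction map to $Y_x$. It shows that for general $\alpha$ the rank of
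\begin{equation}\label{eq:ev}
H^0(Y,\OO_Y(m_iK_Y)\otimes\alpha)\to H^0(Y_x,\OO_{Y_x}(m_iK_Y)\otimes\alpha)
\end{equation}
is a positive multiple of $|G|$. The target has dimension $|G|$, so \eqref{eq:ev} is surjective for general $\alpha$.

Now let $\alpha$ be arbitrary and let $\beta$ be general. Multiplying sections of $\OO_Y(m_1K_Y)\otimes\beta$ by sections of $\OO_Y(m_2K_Y)\otimes\alpha\beta^{-1}$, we see that
$$H^0(Y,\mathcal A\otimes\alpha)\to H^0(Y_x,\mathcal A_{|Y_x}\otimes\alpha)$$
is surjective. Set $\mathcal K=a_*(\mathcal I_{Y_x}\otimes\mathcal A)$. The sequence
$$0\to\mathcal K\to a_*\mathcal A\to a_*(\mathcal A_{|Y_x})\to0$$
is exact, because $a$ is finite over a neighbourhood of $a(Y_x)$. So $\mathcal K$ also has the vanishing property \eqref{eq:IT}, and it is continuously globally generated.

Let $y\in U$ be a point different from $x$. The map $\mathcal K\to a_*(\mathcal A_{|Y_y})$ is surjective, so by continuous global generation its continuous rank is positive. By Theorem \ref{thm:div}, that rank equals $|G|$. In other words, for general $\alpha$ the sections of $\mathcal A\otimes\alpha$ that vanish on $Y_x$ take arbitrary values on $Y_y$.

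We multiply these by sections of $\OO_Y(m_3K_Y)\otimes\alpha^{-1}$ and use the surjectivity of \eqref{eq:ev} at $y$. This yields a section of $mK_Y$ that vanishes on $Y_x$ and whose restriction to $Y_y$ is nonzero and $G$-invariant. Its average over $G$ is a section of $mK_W$ that vanishes at $x$ but not at $y$. Hence $|mK_W|$ separates any two points of $U$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{ex}[Optimality of the constant]
Let $W$ be an abelian variety and let $L$ be an ample line bundle on it. Take $X=W\times F$, $B=0$ and $N=f^*L$. Both sides of the inequality of Theorem \ref{thm:main} are equal to $p_g(F)L^n/n!$. Moreover, by the definition of the volume, the constant $1/n!$ in \eqref{eq:main} cannot be increased on any single $W$.
\end{ex}

\begin{ex}[The role of the fundamental group]
Inequality \eqref{eq:main} fails for $\OO_{\pp^n}(1)$. It can also fail for the canonical bundle of a variety of general type: a resolution of the general hypersurface of degree $46$ in $\pp(4,5,6,7,23)$ has $P_2=P_3=0$.
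\end{ex}

\begin{ex}[Double covers]\label{ex:double}
Let $(A,\Theta)$ be a principally polarized abelian $n$-fold, and let $W\to A$ be a double cover branched along a smooth member of $|2\Theta|$. Then $\vol(W)=2\,n!$, and $P_m(W)=m^n+(m-1)^n$ for $m\ge2$. So the exponential growth in $n$ given by \eqref{eq:conseq} cannot be replaced by a faster one.
\end{ex}

\begin{qst}
Is $\vol(W)\ge 2\,n!$ for every $W$ of general type with generically large algebraic fundamental group? By \eqref{eq:sandwich}, a positive answer would give $P_m(W)\ge 2(m-1)^n$, which is close to the value in Example \ref{ex:double}.
\end{qst}

\begin{ex}[Regular varieties]
Let $T$ be Igusa's threefold, a free quotient of a product of three elliptic curves by $(\Z/2)^2$ with $b_1(T)=0$. Let $W$ be a smooth complete intersection of ample divisors in a power of $T$, of positive codimension and of dimension at least $2$. By adjunction and the Lefschetz theorem, $W$ satisfies the assumptions of Theorem \ref{thm:birational}, although $\Pic^0(W)=0$.
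\end{ex}

\begin{qst}
Does Theorem \ref{thm:birational} hold, possibly with a larger absolute constant, when $\Gamma$ has torsion? In that case $G$ may have fixed points on $A$, and Theorem \ref{thm:div} is not available.
\end{qst}

\begin{thebibliography}{EKL}

\bibitem[Ba]{Ba} M.\,A. Barja, \emph{Generalized Clifford--Severi inequality and the volume of irregular varieties}, Duke Math. J. \textbf{164} (2015).

\bibitem[BPS]{BPS} M.\,A. Barja, R. Pardini, L. Stoppino, \emph{Linear systems on irregular varieties}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem[CH]{CH} J.\,A. Chen, C.\,D. Hacon, \emph{Linear series of irregular varieties}, in: Algebraic Geometry in East Asia (Kyoto, 2001), World Scientific, 2002.

\bibitem[CI]{CI} S. Chintapalli, J.\,N.\,N. Iyer, \emph{Embedding properties of linear series on hyperelliptic varieties}, arXiv:1301.0706.

\bibitem[DD]{DD} G. Di Cerbo, L.\,F. Di Cerbo, \emph{On Seshadri constants of varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{19} (2019).

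\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).

\bibitem[HM]{HM} C.\,D. Hacon, J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006).

\bibitem[JLT]{JLT} Z. Jiang, M. Lahoz, S. Tirabassi, \emph{On the Iitaka fibration of varieties of maximal Albanese dimension}, Int. Math. Res. Not. (2013).

\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).

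\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Shafarevich Maps and Automorphic Forms}, Princeton University Press, 1995.

\bibitem[KL]{KL} A. K\"uronya, V. Lozovanu, \emph{Infinitesimal Newton--Okounkov bodies and jet separation}, Duke Math. J. \textbf{166} (2017).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem[Pa]{Pa} R. Pardini, \emph{The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. \textbf{159} (2005).

\bibitem[PP]{PP} G. Pareschi, M. Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. \textbf{16} (2003).

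\bibitem[Ta1]{Ta1} S. Takayama, \emph{Non-vanishing theorems on an algebraic variety with large fundamental group}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem[Ta2]{Ta2} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006).

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983).

\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Canonical growth conditions associated to ample line bundles}, Duke Math. J. \textbf{167} (2018).

\end{thebibliography}

\end{document}
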